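\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Nil}{\mathcal{N}}
\newcommand{\bL}{\mathbf{L}}
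\newcommand{\git}{/\!\!/}
\newcommand{\hkq}{/\!\!/\!\!/}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\on}{\operatorname}

\begin{document}

\title{Hyperk\"ahler Kirwan Surjectivity and $SU(2)$-Fixed Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a smooth affine symplectic variety with a Hamiltonian action of the complexification of a compact connected group $K$. We prove that the cokernel of the Kirwan map, for any orbifold reduction of $\M$, is controlled by the fixed loci of the nontrivial homomorphisms $SU(2)\rightarrow K$. When $\M$ is nonnegatively graded, as is the cotangent bundle of any smooth affine variety, the twisted equivariant cohomology of these loci supplies all the classes that the Kirwan map misses. We obtain a recursion for the Betti and mixed Hodge numbers of every such reduction, and a necessary and sufficient condition for Kirwan surjectivity to hold for $\M$ and all its products. The smallest counterexample of McGerty and Nevins serves as the test for this condition.
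\end{abstract}

\maketitle

\section{Introduction}
Let a compact connected Lie group $K$ act on a complete hyperk\"ahler manifold $\M$, with moment map $(\mu_{\C},\mu_{\R})$ and with orbifold quotient $\M\hkq K$ at a central level $(0,\xi)$. Restriction to the level set defines the \emph{hyperk\"ahler Kirwan map}
\begin{equation}\label{eq:hk}
H^*_K(\M)\longrightarrow H^*(\M\hkq K).
\end{equation}
For K\"ahler quotients of compact manifolds, Kirwan \cite{Kirwan} proved that the analogous map is onto, and she computed the Betti numbers of the quotient recursively from the fixed loci of tori. A hyperk\"ahler counterpart of this theory has long been sought (cf.\ \cite{JKK}). Surjectivity holds for hypertoric manifolds \cite{Konno} and for quiver varieties \cite{MN-quiver}. However, McGerty and Nevins \cite{MN} showed that it fails for $U(n)$ acting on $T^*(SL_n\times\C^n)$, and they pointed out that no general description of the image was available.

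This paper develops such a theory for arbitrary, in general nonlinear, actions on manifolds that are affine varieties in one complex structure. The change needed in Kirwan's picture is that the fixed loci of $SU(2)$ must be used along with those of tori.

\vspace{.3em}

Write $G=K_{\C}$. By a \emph{Hamiltonian $G$-variety} we mean a smooth affine $G$-variety $\M$, possibly disconnected, with an invariant algebraic symplectic form and an equivariant moment map $\mu:\M\rightarrow\fg^*$. Put $\N=\mu^{-1}(0)$. A character $\chi$ of $G$ is \emph{regular} if $G$ has finite stabilizers on the $\chi$-semistable locus $\N^{\sst}$. The quotient $\X=\N^{\sst}/G$ is then an orbifold, with Kirwan map
\[
\kappa: H^*_G(\N)\longrightarrow H^*_G(\N^{\sst})=H^*(\X).
\]
We call $\M$ \emph{graded} if it has a $\Gm$-action commuting with $G$ such that $\lim_{t\to0}t\cdot m$ exists for all $m$, and $\mu(t\cdot m)=t^\ell\mu(m)$ for some $\ell>0$. For example, $T^*Y$ is graded for every smooth affine $G$-variety $Y$. In the graded case $H^*_G(\N)=H^*_K(\M)$, so $\kappa$ is the map \eqref{eq:hk} whenever the GIT and hyperk\"ahler quotients agree. They agree for the manifolds considered in \cite{MN}, by Theorem 1.1 there, and also under a mild growth condition on the metric (Proposition \ref{prop:KN}).

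For $x\in\fg$, let $\M^x$ be the zero locus of the corresponding vector field, and set
\[
d_x(m)=\on{rank}(x|_{T_m\M})-2\dim (G\cdot x)\qquad\text{for } m\in \M^x.
\]
For a homomorphism $\phi:SL_2\rightarrow G$, let $G_\phi$ be its centralizer, let $\M^\phi$ and $\N^\phi$ be its fixed loci, and let $e=d\phi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The function $\mu_e=\langle\mu,e\rangle$ is Morse--Bott (Lemma \ref{lem:MB}). The orientations of the negative directions of $\on{Re}\mu_e$ form a rank one local system $\epsilon_\phi$ on $\M^\phi$, which is trivial when $\M=T^*Y$. Define
\[
E_\phi=H_{G_\phi}^{*-d_e}(\N^\phi,\epsilon_\phi),
\]
where the locally constant shift $d_e$ is applied to each component separately. List the conjugacy classes of homomorphisms as $\phi_0=1,\phi_1,\dots,\phi_s$, in order of nondecreasing $\dim (G\cdot e)$. These correspond to the conjugacy classes of homomorphisms $SU(2)\rightarrow K$.

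\begin{thm}\label{thm:main}
Let $\M$ be a Hamiltonian $G$-variety and let $\chi$ be a regular character. There is a filtration
\[
\on{Im}(\kappa)=F_0\subseteq F_1\subseteq\dots\subseteq F_s=H^*(\X)
\]
with the following properties.
\begin{enumerate}
\item Each $F_j/F_{j-1}$ is a subquotient of $E_{\phi_j}$.
\item If $\M$ is graded, then $E_\phi=H^{*-d_e}_{G_\phi}(\M^\phi,\epsilon_\phi)$, and there are canonical surjections $E_{\phi_j}\rightarrow F_j/F_{j-1}$ of mixed Hodge structures.
\item The maps in \emph{(2)} are bijective in all degrees smaller than the least value of $d_x(m)$ with $x\in\fg$ non-nilpotent and $m\in\M^x$.
\end{enumerate}
\end{thm}

Part (1) immediately gives a surjectivity theorem that needs no grading.

\begin{corollary}\label{cor:abelian}
The map $\kappa$ is surjective in all degrees smaller than the least value of $d_e$ on the loci $\N^\phi$ with $\phi\neq1$. It is surjective in every degree if the stabilizers of the $K$-action on $\N$ have abelian Lie algebras.
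\end{corollary}

The second theorem computes the cohomology of $\X$. Fix a maximal torus of $G$ and a Weyl-invariant inner product on its space $\ft_{\Q}$ of rational cocharacters, which we thereby identify with the rational characters. Choose a closed equivariant embedding of $\M\times\fg$ in a representation $W$. A \emph{flat} is the common kernel in $\ft_{\Q}$ of a possibly empty set of weights of $W$. Let $\cB$ be the finite set consisting of $0$ and the orthogonal projections of $\chi$ to the flats, taken up to the Weyl group.

For $\beta\in\cB$, the part $\M^\beta_d$ of $\M^\beta$ on which $d_\beta=d$ is a Hamiltonian variety for the centralizer $G_\beta$. Write $P(H)=\sum h^{p,q}(H^k)u^pv^qt^k$ for the mixed Hodge series of $H$, and put $\bL=uvt^2$.

\begin{thm}\label{thm:recursion}
For graded $\M$ and rational characters $\chi$, the identities
\begin{equation}\label{eq:recursion}
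\sum_{j=0}^s P(E_{\phi_j})=Q(\M,G,\chi)+\sum_{0\neq\beta\in\cB}\ \sum_d \bL^{d/2}\,Q(\M^\beta_d,G_\beta,\chi-\beta)
\end{equation}
determine series $Q(\M,G,\chi)$ in finitely many steps. If $\chi$ is regular, then $Q(\M,G,\chi)=P(H^*(\X))$.
\end{thm}

The terms with $j>0$ cannot be replaced by data from tori. In Section \ref{sec:curve} we give an example in which $\M$ and all its torus-fixed loci have only even cohomology, while $H^3(\X)$ is a Tate twist of $H^1$ of an arbitrary hyperelliptic curve.

The third theorem shows that the obstruction in Theorem \ref{thm:main} is the right one. A \emph{companion} of $\M$ consists of a homomorphism $G'\rightarrow G$ of connected reductive groups whose kernel has abelian Lie algebra, a graded Hamiltonian $G'$-variety $\M'$, and a character of $G'$ that is regular for $\M\times\M'$. Each $\phi\neq1$ gives two \emph{test companions}. In both, $G'=SL_2\times\Gm$ maps to $G$ by $(g,z)\mapsto\phi(g)$, and the character is $z$. The varieties are
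\[
\M'=T^*(SL_2\times\C^2)\qquad\text{and}\qquad \M'=T^*(SL_2\times\C^2)\times S.
\]
Here $(g,z)$ acts on $SL_2$ by conjugation, on $\C^2$ by $zg$, and on the symplectic plane $S=\C^2$ by $g$. The first is the case $n=2$ of \cite{MN}.

\begin{thm}\label{thm:criterion}
For a graded Hamiltonian $G$-variety $\M$, the following are equivalent.
\begin{enumerate}
\item The Kirwan map of $\M\times\M'$ is surjective for every companion.
\item The Kirwan map of $\M\times\M'$ is surjective for the test companions.
\item $H^*(\M^\phi,\epsilon_\phi)=0$ for every $\phi\neq1$.
\end{enumerate}
For $\M=T^*Y$, these conditions hold if and only if all stabilizers of the $K$-action on $Y$ have abelian Lie algebras.
\end{thm}

We make no claim about non-algebraic hyperk\"ahler manifolds. Nor do we determine the kernels of the individual maps in Theorem \ref{thm:main}(2) outside the range given in (3).

\vspace{.3em}

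Our method has its origins in the theory of quivers. Sums over Jordan types occur in the point counts of Hua \cite{Hua} and Hausel \cite{Hausel}. Davison \cite{Davison} studied the cohomology of preprojective stacks through the vanishing cycles of the function $\langle\mu(m),x\rangle$ on $\M\times\fg$, stratifying by the Jordan type of $x$. Cohomology with nilpotent supports in $x$ is a form of microlocal homology; see \cite{DHKSV}. For Kirwan surjectivity and purity in Borel--Moore homology, see \cite{HL, Hennecart, BDIKP}.

For quivers, the long exact sequences that arise break up because the cohomology involved is pure. This is false for a nonlinear $\M$, already for $T^*SL_n$. We therefore work with sheaves on quotients of $\M$. The main step is to identify the contribution of a nilpotent orbit with a local system on an $SL_2$-fixed locus (Proposition \ref{prop:orbit}). Kinjo's decomposition theorem \cite{Kinjo} then splits the sequences before we take global sections.

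\begin{convention}
Varieties are complex, cohomology has rational coefficients, and functors are derived. Equivariant complexes are bounded-below complexes of mixed Hodge modules on quotient stacks \cite{Saito, Tubach}. ``Pure'' means pure of weight zero. For even $d$ we write $\cF\langle d\rangle=\cF[-d](-d/2)$; this operation preserves purity.
\end{convention}

\section{Construction of the Filtration}
\subsection{Standard Tools}\label{sec:tools}
We normalize vanishing cycles so that, on underlying sheaves,
\[
\varphi_f\cF=\big(R\Gamma_{\{\on{Re}f\leq0\}}\cF\big)\big|_{f^{-1}(0)},
\]
extended by zero. A morphism of complexes of mixed Hodge modules is invertible if the underlying non-equivariant morphism of complexes of sheaves is. We use the following known results.

\vspace{.4em}
\noindent
(A) \emph{Good quotients} \cite[Theorem 1.1 and Appendix]{Kinjo}. Let a reductive group $H$ act on a variety $Y$ with a good quotient, and let $p:[Y/H]\rightarrow Y\git H$ be the natural map. Then $p_*$ preserves purity, and it commutes with $\varphi_f$ for invariant functions $f$. Direct images by projective morphisms have the same two properties \cite{Saito}.

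\vspace{.4em}
\noindent
(B) \emph{Weights} \cite{Saito}. On a variety, a distinguished triangle $\cF'\rightarrow\cF\rightarrow\cF''\rightarrow\cF'[1]$ with $\cF'$ and $\cF''$ pure is split.

\vspace{.4em}
\noindent
(C) \emph{Finiteness} \cite{Luna}. If $Y$ is an affine $G$-variety and $H\subseteq G$ is reductive, then $Y^H\git Z_G(H)\rightarrow Y\git G$ is finite. (Luna uses the normalizer, in which $H\cdot Z_G(H)$ has finite index.)

\vspace{.4em}
\noindent
(D) \emph{Contraction}. Let $\Gm$ act on an affine variety $Y$ so that $\rho(y)=\lim_{t\to0}t\cdot y$ always exists. Call a complex of sheaves \emph{conic} if its cohomology sheaves are constant along the orbits of $\R_{>0}$. For conic $\cF$, restriction gives $\rho_*\cF\cong\cF|_{Y^{\Gm}}$. The same holds on $Y\times U$ for any variety $U$ with trivial action. This is \cite[Proposition 3.7.5]{KS}, once we embed $Y$ in a representation and make the positive weights of $\R_{>0}$ equal by a homeomorphism.

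\vspace{.4em}
\noindent
(E) \emph{Symplectic slices} \cite{Losev}. Let $m\in\N$ have closed orbit and stabilizer $H$. There is a symplectic representation $V$ of $H$ such that a saturated analytic neighborhood of $G\cdot m$ is isomorphic, as a Hamiltonian $G$-manifold, to a saturated analytic neighborhood of the zero section of
\begin{equation}\label{eq:model}
G\times_H(\mathfrak{h}^\perp\oplus V),\qquad \mu[g,\eta,v]=g\cdot\big(\eta+\mu_V(v)\big).
\end{equation}
Here $\mathfrak{h}^*$ is embedded $H$-equivariantly in $\fg^*$, and a saturated set is the preimage of a subset of the affine quotient. The isomorphism takes $G\cdot m$ to the zero section and descends to a homeomorphism between open subsets of the quotients.

\subsection{Zeros of a Nilpotent Vector Field}
Fix $\phi$ and the corresponding $e$, and put $\lambda(t)=\phi(\on{diag}(t,t^{-1}))$.

\begin{lemma}\label{lem:MB}
The cocharacter $\lambda$ contracts $\M^e$ onto $\M^\phi$ as $t\to0$. The function $\mu_e$ is Morse--Bott with critical locus $\M^e$, and it vanishes there.
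\end{lemma}
\begin{proof}
Embed $\M$ in a representation. The kernel of $e$ is spanned by highest weight vectors. Its $\lambda$-weights are therefore nonnegative, and its part of weight zero is fixed by $SL_2$. This proves the first claim.

The critical scheme of $\mu_e$ is the zero scheme of the vector field $e$. For $m\in\M^\phi$, complete reducibility gives an $SL_2$-equivariant map $\M\rightarrow T_m\M$ that is \'etale at $m$. Near $m$ the zero scheme is thus \'etale over a linear subspace, and so it is smooth. Its singular locus is closed, $\lambda$-stable and disjoint from $\M^\phi$, hence empty. Finally, $\mu_e$ is locally constant on $\M^e$ and has nonzero $\lambda$-weight, so it is zero there.
\end{proof}

Let $r=\on{rank}(e|_{T_m\M})$, which is the codimension of $\M^e$ at $m$. By the lemma, $\varphi_{\mu_e}\Q_{\M}=\epsilon[-r]$ for a $G_e$-equivariant rank one local system $\epsilon$ on $\M^e$. Its restriction to $\M^\phi$ is $\epsilon_\phi$. An isometry of the normal space, for the Hessian form, acts on the stalk of $\epsilon$ by its determinant. Where $r$ is even, the usual computation for a nondegenerate quadratic form gives $\varphi_{\mu_e}\Q_{\M}=\epsilon\langle r\rangle$ as a complex of Hodge modules, with $\epsilon$ of type $(0,0)$.

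\begin{lemma}\label{lem:sign}
The element $\phi(-1)$ acts on $\epsilon_\phi$ by $(-1)^r$. If $\M=T^*Y$, then $r$ is even and $\epsilon_\phi$ is equivariantly trivial.
\end{lemma}
\begin{proof}
Write $T_m\M=\bigoplus\on{Sym}^{k_i}\C^2$. Then $r=\sum k_i$, and the determinant of $\phi(-1)$ on $T_m\M/\ker e$ is $\prod(-1)^{k_i^2}=(-1)^r$.

If $\M=T^*Y$, then $\M^\phi=T^*(Y^\phi)$, and it suffices to work along the zero section. There the Hessian is, up to a scalar, the form $(v,\eta)\mapsto\eta(ev)$ on $T_yY\oplus T_y^*Y$. The image of $T^*_yY$ in the normal space is isotropic of half the dimension. It projects isomorphically to a maximal negative subspace for the real part of the form, and so gives that subspace a canonical orientation.
\end{proof}

The central element $\phi(-1)$ of $G_\phi$ acts trivially on $\M^\phi$. Hence the components with $r$ odd contribute nothing to $E_\phi$, or to the direct image of $\epsilon_\phi$ under any map from $[\N^\phi/G_\phi]$ to a variety. We give $E_\phi$ the mixed Hodge structure $H^*_{G_\phi}(\N^\phi,\epsilon_\phi)\langle d_e\rangle$, using the components with $r$ even.

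\subsection{Vanishing Cycles with Nilpotent Supports}\label{sec:construction}
Put $Z=\M\times\fg$ and $f(m,x)=\langle\mu(m),x\rangle$. The equivariant complex
\[
\Phi=\varphi_f\Q_Z\langle-2\dim G\rangle
\]
is supported on the critical locus $C=\{(m,x): m\in\N\cap\M^x\}$. Let $\Nil\subseteq\fg$ be the nilpotent cone. For a rational character $\chi$, with semistable locus $Z^{\sst}$, define
\[
\cH(\M,G,\chi)=H^*_G\big(Z^{\sst},R\Gamma_{\M\times\Nil}\Phi\big),\qquad \cH(\M,G)=\cH(\M,G,0).
\]
For $\chi=0$ every point is semistable.

Let $\cO=G\cdot e$ be a nilpotent orbit. It is closed in the open set $U=\fg\smallsetminus(\overline{\cO}\smallsetminus\cO)$. Let $i:\M\times\cO\rightarrow\M\times U$ be the inclusion, and let $j$ be the inclusion of its complement. Applying $i^!\varphi_f$ to the triangle $i_*i^!\Q\rightarrow\Q\rightarrow j_*\Q$ gives a distinguished triangle
\begin{equation}\label{eq:triangle}
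\varphi_f\, i^!\Q\longrightarrow i^!\varphi_f\Q\longrightarrow i^!\varphi_f\, j_*\Q .
\end{equation}
We have $i^!\Q=\Q\langle 2\dim G-2\dim\cO\rangle$ and $[(\M\times\cO)/G]=[\M/G_e]$, and under the latter identification $f$ becomes $\mu_e$. After a twist, the first arrow of \eqref{eq:triangle} is therefore a $G_e$-equivariant map on $\M$ from
\[
\Psi_e=\varphi_{\mu_e}\Q_{\M}\langle-2\dim\cO\rangle
\]
to $i^!\Phi$. The complex of sheaves underlying $\Psi_e$ is $\epsilon[-d_e]$. Since $i^!\Phi$ is supported on $\N^e=\N\cap\M^e$, this map factors canonically through a map
\begin{equation}\label{eq:a}
a_e:\Psi_e|_{\N^e}\longrightarrow i^!\Phi .
\end{equation}
In particular $a_0$ gives a map $H^*_G(\N)\rightarrow\cH(\M,G)$.

\begin{lemma}\label{lem:ss}
If $\chi$ is regular, then $\cH(\M,G,\chi)\cong H^*(\X)$, and the composite $H^*_G(\N)\rightarrow\cH(\M,G)\rightarrow H^*(\X)$ is $\kappa$.
\end{lemma}
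\begin{proof}
Let $(m,x)\in C$, so that $x$ lies in the Lie algebra of the stabilizer $G_m$. If $m$ is unstable, then $G_m$ is contained in the parabolic subgroup of an optimal destabilizing cocharacter \cite{Kempf, Hoskins}. That cocharacter has a limit on $x$ as well, and so it destabilizes $(m,x)$. If $m$ is semistable, then $x=0$ by regularity. Thus $C\cap Z^{\sst}=\N^{\sst}\times\{0\}$.

It remains to see that $a_0:\Q_{\N}\rightarrow i^!\Phi$ is invertible over $\N^{\sst}$. There $\mu$ is a submersion, so in local coordinates $f=\sum_{k=1}^n x_ky_k$ with $n=\dim G$. Up to shift, the map on stalks is
\[
H^*\big(\C^{2n},\{x\neq0\}\big)\longrightarrow H^*\big(\C^{2n},\{\on{Re}f>0\}\big).
\]
This is an isomorphism, since both open sets fiber over $\C^n\smallsetminus\{0\}$ with contractible fibers.
\end{proof}

Let $\cO_j$ be the orbit attached to $\phi_j$. The union $A_j=\cO_0\cup\dots\cup\cO_j$ is closed, and $A_s=\Nil$. We define
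\[
\cH_j=H^*_G\big(Z,R\Gamma_{\M\times A_j}\Phi\big),\qquad F_j=\on{Im}\big(\cH_j\rightarrow H^*(\X)\big).
\]

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:recursion}}
\subsection{Contribution of One Orbit}
We keep the notation of Section \ref{sec:construction}. The map $a_e$ compares two operations that do not commute in general. We first study it at the fixed points of a grading. If $\M$ is graded, write $\M_\circ=\M^{\Gm}$; this is a smooth closed subvariety contained in $\N$.

\begin{lemma}\label{lem:conic}
If $\M$ is graded, then the cone of $a_e$ is conic and its restriction to $\M_\circ$ is zero.
\end{lemma}
\begin{proof}
Let $\Gm$ act on $\M\times U$ through the first factor, with limit map $\rho:\M\times U\rightarrow\M_\circ\times U$. The sets $D=\{\on{Re}f\leq0\}$, $f^{-1}(0)$ and $\N$ are stable under $\R_{>0}$, so all the complexes in question are conic.

Put $\cF=j_*\Q$. Since $f$ vanishes on $\M_\circ\times U$, the complexes $\varphi_f\cF$ and $R\Gamma_D\cF$ have the same restriction to that set. By (D), we get $\rho_*\varphi_f\cF\cong\rho_*R\Gamma_D\cF$. The $!$-restriction from $U$ to $\cO$ commutes with $\rho_*$ and with $R\Gamma_D$, and it kills $\cF$. Hence $\rho_*i^!\varphi_f\cF=0$.

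By (D) again, the third term of \eqref{eq:triangle} vanishes along $\M_\circ\times\cO$. So $\Psi_e\rightarrow i^!\Phi$ is invertible on stalks at points of $\M_\circ$. Restricting $\Psi_e$ to $\N^e$ does not change these stalks, because $\M_\circ\subseteq\N$.
\end{proof}

\begin{prop}\label{prop:orbit}
For every Hamiltonian $G$-variety $\M$, the map $a_e$ becomes invertible after direct image along $[\M/G_e]\rightarrow\M\git G$. The direct image of $i^!\Phi$ is canonically isomorphic to the direct image of $\epsilon_\phi\langle d_e\rangle$ from $[\N^\phi/G_\phi]$. In particular,
\[
H^*_G(\M\times\cO,\,i^!\Phi)\cong E_\phi .
\]
\end{prop}
\begin{proof}
Let $\cK$ be the complex of sheaves on $\M$ underlying the cone of $a_e$, and let $\pi:\M\rightarrow\M\git G$ be the quotient map. The map in the statement factors through $(\M\git G)\times BG_e$. By smooth base change, it therefore suffices to prove that $\pi_*\cK=0$.

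This holds away from the closed set $\pi(\N)$. Let $b\in\pi(\N)$; then the closed orbit over $b$ lies in $\N$. The construction of $\cK$ uses only the analytic $G$-manifold $\M$ and the map $\mu$. By (E), we may compute the stalk $(\pi_*\cK)_b$ in the model \eqref{eq:model}.

Grade the model by giving $\mathfrak{h}^\perp$ weight $2$ and $V$ weight $1$. Its affine quotient $(\mathfrak{h}^\perp\oplus V)\git H$ then contracts to the single point $b$. Applying (D) on the quotient and then on the model gives
\[
(\pi_*\cK)_b\cong R\Gamma(\M,\cK)\cong R\Gamma(\M_\circ,\cK|_{\M_\circ}),
\]
which is zero by Lemma \ref{lem:conic}. This proves the first claim.

The group $G_\phi$ is a Levi factor of $G_e$, so $G_e/G_\phi$ is an affine space. We may thus replace $G_e$ by $G_\phi$ in computing the direct image of $\Psi_e|_{\N^e}$. The cocharacter $\lambda$ commutes with $G_\phi$, preserves $\pi$, and contracts $\N^e$ onto $\N^\phi$. The second claim now follows from (D), and the third follows by taking cohomology.
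\end{proof}

\subsection{Splitting in the Graded Case}
Proposition \ref{prop:orbit} gives long exact sequences of mixed Hodge structures
\begin{equation}\label{eq:les}
\dots\longrightarrow\cH_{j-1}^k\longrightarrow\cH_j^k\longrightarrow E_{\phi_j}^k\longrightarrow\cH_{j-1}^{k+1}\longrightarrow\cdots.
\end{equation}

\begin{prop}\label{prop:split}
If $\M$ is graded, then $E_\phi=H^*_{G_\phi}(\M^\phi,\epsilon_\phi)\langle d_e\rangle$, and the connecting maps in \eqref{eq:les} vanish. Thus $\cH(\M,G)$ has a filtration with graded pieces $E_{\phi_j}$.
\end{prop}
\begin{proof}
The grading contracts both $\M^\phi$ and $\N^\phi$ onto $\M_\circ^\phi$, which gives the first claim. Consider the composite
\[
q:[Z/G]\longrightarrow\M\git G\longrightarrow\M_\circ\git G,
\]
where the second map is induced by $m\mapsto\lim_{t\to0}t\cdot m$. Put $\cK_j=q_*R\Gamma_{\M\times A_j}\Phi$, with $\cK_{-1}=0$, and write $\phi=\phi_j$. By Proposition \ref{prop:orbit} and (D), the cone of $\cK_{j-1}\rightarrow\cK_j$ is the direct image of $\epsilon_\phi\langle d_e\rangle$ along
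\[
[\M_\circ^\phi/G_\phi]\longrightarrow\M_\circ^\phi\git G_\phi\longrightarrow\M_\circ\git G .
\]
The affine variety $\M_\circ^\phi$ is smooth, being the fixed locus of the reductive group $SL_2\times\Gm$. So $\epsilon_\phi\langle d_e\rangle$ is pure on its components with $r$ even, and the other components contribute zero. By (A) and (C), the cone is pure.

Induction and (B) now show that each $\cK_j$ is pure and that each map $\cK_{j-1}\rightarrow\cK_j$ is split injective. Taking cohomology gives the result.
\end{proof}

\subsection{Unstable Strata}
We recall the Hesselink--Kirwan--Ness stratification of the smooth affine variety $Z$; see \cite[Sections 12--13]{Kirwan} and \cite[Section 2]{Hoskins}. For $\beta\in\ft_{\Q}$ with $(\chi,\beta)=(\beta,\beta)$, let $Z_\beta$ be the $(\chi-\beta)$-semistable locus for the action of $G_\beta$ on $Z^\beta=\M^\beta\times\fg_\beta$. Let $Z_\beta^+$ be the set of points whose limit under $-\beta$ lies in $Z_\beta$, and let $P_\beta$ be the corresponding parabolic subgroup. The strata are the nonempty sets
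\[
S_\beta=G\cdot Z_\beta^+\cong G\times_{P_\beta}Z_\beta^+,
\]
with $\beta$ taken up to the Weyl group. They can be ordered so that all initial unions are closed, with $S_0=Z^{\sst}$ last. Each $Z_\beta^+\rightarrow Z_\beta$ is a bundle of affine spaces.

Let $\fs$ be the smallest flat containing $\beta$. The torus corresponding to $\fs$ acts trivially on $W^\beta$. So if $Z_\beta\neq\emptyset$, then $\chi-\beta$ is orthogonal to $\fs$, which means that $\beta$ is the projection of $\chi$ to $\fs$. We may therefore index the strata by $\cB$, allowing empty ones.

\begin{prop}\label{prop:unstable}
For every Hamiltonian $G$-variety $\M$ and every rational character $\chi$, the space $\cH(\M,G)$ has a filtration with graded pieces
\[
\bigoplus_d\cH(\M^\beta_d,G_\beta,\chi-\beta)\langle d\rangle,\qquad \beta\in\cB .
\]
The map to the last piece is the restriction $\cH(\M,G)\rightarrow\cH(\M,G,\chi)$, which is therefore surjective.
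\end{prop}
\begin{proof}
The symplectic form pairs the positive and negative weight spaces of $\beta$ on $T_m\M$. Hence $Z_\beta^+$ has codimension $\frac12\on{codim}\M^\beta+\dim G/P_\beta$, and $S_\beta$ has codimension $c=\frac12\on{codim}\M^\beta$. Here $c$ is a locally constant function on $Z_\beta$.

Let $p:[Z/G]\rightarrow Z\git G$, and filter $p_*\Q$ by supports in the closed unions of strata. The map $[S_\beta/G]\rightarrow[Z_\beta/G_\beta]$ is a composite of a bundle of affine spaces and a map whose fiber is the classifying stack of a unipotent group. It is compatible with the maps to $Z\git G$. By the Thom isomorphism, the graded piece belonging to $S_\beta$ is therefore the direct image of $\Q\langle 2c\rangle$ along
\[
p_\beta:[Z_\beta/G_\beta]\longrightarrow Z_\beta\git G_\beta\longrightarrow Z^\beta\git G_\beta\longrightarrow Z\git G .
\]
The first map is as in (A), the second is projective, and the third is finite by (C). So $p_{\beta*}$ preserves purity and commutes with vanishing cycles. All the graded pieces are thus pure, and by (B) the filtration of $p_*\Q$ splits.

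Now apply $\varphi_f\langle-2\dim G\rangle$ on $Z\git G$, and take cohomology with supports in the fiber of $Z\git G\rightarrow\fg\git G$ over $0$. The complex $p_*\Q$ gives $\cH(\M,G)$. The preimage of that fiber in $Z^\beta$ is the product of $\M^\beta$ with the nilpotent cone of $\fg_\beta$. Moreover, $f$ restricts to the function attached to the Hamiltonian $G_\beta$-variety $\M^\beta$. The piece indexed by $\beta$ thus gives $\cH(\M^\beta,G_\beta,\chi-\beta)$, twisted by
\[
2c-2\dim G+2\dim G_\beta=d_\beta .\qedhere
\]
\end{proof}

\subsection{Conclusion of the Proofs}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:orbit} for $\cO=\{0\}$ gives $\cH_0=H^*_G(\N)$, so $F_0=\on{Im}(\kappa)$ by Lemma \ref{lem:ss}. Proposition \ref{prop:unstable} gives $F_s=H^*(\X)$. The space $F_j/F_{j-1}$ is a quotient of the cokernel of $\cH_{j-1}\rightarrow\cH_j$. By \eqref{eq:les} this cokernel embeds in $E_{\phi_j}$, which proves (1). In the graded case it equals $E_{\phi_j}$ by Proposition \ref{prop:split}, which proves (2).

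For (3), it suffices to show that the pieces with $\beta\neq0$ in Proposition \ref{prop:unstable} vanish in the stated range. By the same proposition, each $\cH(\M^\beta_d,G_\beta,\chi-\beta)$ is a quotient of $\cH(\M^\beta_d,G_\beta)$. By Proposition \ref{prop:split}, the piece indexed by $\beta$ thus vanishes below the least value of $d_\beta+d'_e$. Here $e\in\fg_\beta$ is nilpotent, and $d'_e$ is computed for the action of $G_\beta$ on $\M^\beta$. The Jordan decomposition gives $d_\beta+d'_e=d_{\beta+e}$, and $\beta+e$ is not nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recursion}]
By Propositions \ref{prop:split} and \ref{prop:unstable}, the series $Q(\M,G,\chi)=P(\cH(\M,G,\chi))$ satisfy \eqref{eq:recursion}. Lemma \ref{lem:ss} identifies them when $\chi$ is regular.

To see that the recursion ends, use the embedding of $\M^\beta_d\times\fg_\beta$ in $W^\beta$. Let $\fs$ be the smallest flat containing $\beta$. Every flat of $W^\beta$ contains $\fs$, and $\chi-\beta$ is orthogonal to $\fs$. A nonzero index at the next step therefore lies outside $\fs$, and the smallest flat containing it is strictly larger. The depth of the recursion is thus at most the rank of $G$.
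\end{proof}

\begin{remark}\label{rem:equivariant}
Let a finite group $\Gamma$ act on the graded Hamiltonian $G$-variety $\M$. The filtrations in Propositions \ref{prop:split} and \ref{prop:unstable}, and the identifications of their graded pieces, are natural; the splittings served only to show that connecting maps vanish. Hence \eqref{eq:recursion} also holds with coefficients in the representation ring of $\Gamma$.
\end{remark}

\begin{remark}\label{rem:regular}
If $\chi$ is nonzero on every nonzero flat, then it is regular. Otherwise some point of $\N^{\sst}$ whose orbit is closed in $\N^{\sst}$ would have an infinite reductive stabilizer. After conjugation, this point would be fixed by a nonzero element of $\ft_{\Q}$, and hence by the smallest flat containing that element. Semistability would force $\chi$ to vanish on this flat.
\end{remark}

\section{Rank One and Proof of Theorem \ref{thm:criterion}}
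Let $\sR$ be a graded Hamiltonian $SL_2$-variety, and let $T\subset SL_2$ be the diagonal torus. Let $G=SL_2\times\Gm$ act on $\sR\times T^*\C^2$, with $(g,z)$ acting on $\sR$ by $g$ and on $\C^2$ by $zg$. Take $\chi(g,z)=z$, and write $\X(\sR)$ for the quotient.

\begin{prop}\label{prop:rankone}
The character $\chi$ is regular, and
\begin{multline*}
P\big(H^*(\X(\sR))\big)=(1+\bL)\,P\big(H^*_{SL_2}(\sR)\big)+\sum_{F}\bL^{r/2-1}P\big(H^*(F,\epsilon)\big)\\
-\sum_{F'}\frac{\bL^{c/2-1}}{1-\bL}\,P\big(H^*(F')\big).
\end{multline*}
Here $F$ runs over the components of $\sR^{SL_2}$ on which the rank $r$ of $e$ is even, and $F'$ runs over the components of $\sR^T$, with $c=\on{codim}F'$.
\end{prop}
\begin{proof}
Use orthonormal coordinates $(a,b)$ on $\ft_{\Q}$ in which the weights of $\C^2$ are $b\pm a$ and $\chi=(0,1)$. The nonzero proper flats are the lines $a=0$ and $a=\pm b$. So $\chi$ is regular by Remark \ref{rem:regular}, and $\cB=\{0,(0,1),(\frac12,\frac12)\}$.

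Put $A=P(H^*_{SL_2}(\sR))$ and $B=\sum_F\bL^{r/2-2}P(H^*(F,\epsilon))$. Since $e$ has rank $2$ on $T^*\C^2$, the left side of \eqref{eq:recursion} is $(A+\bL B)/(1-\bL)$.

For $\beta=(0,1)$, the fixed locus is $\sR$, and we have $G_\beta=G$, $d_\beta=4$ and $\chi-\beta=0$. This index contributes $\bL^2(A+B)/(1-\bL)$.

For $\beta=(\frac12,\frac12)$, the fixed locus is $\sR^T\times T^*\C$, and we have $G_\beta=T\times\Gm$ and $d_\beta=c-2$. At the next step the only nonzero index is $\chi-\beta$, with fixed locus $\sR^T$ and $d=2$. Thus
\[
Q(F'\times T^*\C,\,G_\beta,\,\chi-\beta)=\frac{1-\bL}{(1-\bL)^2}\,P(H^*(F')).
\]
Subtracting the two contributions gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
A product of graded Hamiltonian varieties is graded, after the two $\Gm$-actions are rescaled to give the moment maps the same weight.

Assume (3), and take any companion. A nontrivial $\phi':SL_2\rightarrow G'$ induces a nontrivial $\phi:SL_2\rightarrow G$. Its fixed locus is $\M^\phi\times(\M')^{\phi'}$, with local system $\epsilon_\phi\boxtimes\epsilon_{\phi'}$. By the K\"unneth formula this local system has no cohomology, and hence no equivariant cohomology. Theorem \ref{thm:main}(2) now gives (1).

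The characters of the test companions are regular by Proposition \ref{prop:rankone}, so (1) implies (2).

Assume (2), and let $SL_2$ act on $\M$ through $\phi\neq1$. Take $\sR=\M\times T^*SL_2$, so that $\X(\sR)$ is the quotient for the first test companion. Following \cite{MN}, consider the involution $\tau$ induced by multiplication by $-1$ on the variety $SL_2$. Since $SL_2$ and $T$ are connected, $\tau$ acts trivially on $H^*(\sR)$ and on the cohomology of $\sR^T=\M^T\times T^*T$. By the Leray spectral sequence it acts unipotently, and hence trivially, on $H^*_{SL_2}(\sR)$ and on the source of the Kirwan map.

On the other hand, $\tau$ exchanges the two halves of $\sR^{SL_2}=\M^\phi\times\{\pm1\}$. The rank of $e$ on the tangent spaces of $T^*SL_2$ at $\pm1$ is $4$. By Proposition \ref{prop:rankone} and Remark \ref{rem:equivariant}, the $(-1)$-eigenspace of $\tau$ on $H^*(\X(\sR))$ has mixed Hodge polynomial
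\[
\sum_F\bL^{r/2+1}P\big(H^*(F,\epsilon_\phi)\big),
\]
where $F$ runs over the components of $\M^\phi$ with $r$ even. If the Kirwan map is surjective, this eigenspace is zero, and so all these cohomology groups vanish.

Replacing $\M$ by $\M\times S$ leaves the fixed locus and its underlying local system unchanged, and increases $r$ by $1$. The second test companion therefore gives the same vanishing on the components with $r$ odd. This proves (3).

Finally, let $\M=T^*Y$. By Lemma \ref{lem:sign}, condition (3) says that $Y^\phi=\emptyset$ for all $\phi\neq1$. Each $\phi$ is conjugate to the complexification of a homomorphism $SU(2)\rightarrow K$. The Lie algebra of a compact group is nonabelian exactly when it contains $\mathfrak{su}(2)$, and the last claim follows.
\end{proof}

\section{Cotangent Bundles of Groups and Hypersurfaces}
\subsection{The Manifolds of McGerty and Nevins}
The paper \cite{MN} considers $\M=T^*(\mathbb{G}\times V)$, where $\mathbb{G}$ is reductive, $G$ acts on $\mathbb{G}$ by left and right translations, and $V$ is a representation of $G$. These manifolds carry complete hyperk\"ahler metrics.

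\begin{corollary}
For every regular character, the mixed Hodge structure on the cohomology of the quotient of $T^*(\mathbb{G}\times V)$ is of Hodge--Tate type.
\end{corollary}
\begin{proof}
Write $\phi_\ell,\phi_r:SL_2\rightarrow\mathbb{G}$ for the left and right components of $\phi$. The fixed locus in $\mathbb{G}$ is the set of elements conjugating $\phi_r$ to $\phi_\ell$. It is either empty or a coset of a reductive group. Reductive groups and their classifying spaces have Hodge--Tate cohomology, and hence so does each $E_\phi$. Now apply Theorem \ref{thm:main}(2).
\end{proof}

For $GL_n$ acting on $T^*(SL_n\times\C^n)$, the homomorphisms $\phi$ correspond to partitions $\nu=1^{m_1}2^{m_2}\cdots$ of $n$. The fixed locus retracts onto the group
\[
\Big\{(g_k)\in\prod_k GL_{m_k}\ :\ \prod_k\det(g_k)^k=1\Big\},
\]
whose number of components is the greatest common divisor of the parts of $\nu$. The center of $SL_n$ acts on $E_\phi$ through this component group. Its faithful characters, which were found in $H^*(\X)$ in \cite{MN}, must therefore come from the irreducible homomorphism $SU(2)\rightarrow U(n)$. The fixed locus of that homomorphism consists of $n$ points, with $d_e=2n-2$.

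\subsection{A Generating Function}
Fix $g\geq1$, and let $GL_n$ act on $GL_n^g$ by simultaneous conjugation. Let $\X_n$ be the quotient of $T^*(GL_n^g\times\C^n)$ for $\chi=\det$, and write $P_t$ for the Poincar\'e polynomial. For a partition $\nu=1^{m_1}2^{m_2}\cdots$ with $\ell(\nu)$ parts, put $\langle\nu,\nu\rangle=\sum_{k,l}\min(k,l)m_km_l$ and
\[
h_\nu=t^{(2-2g)\langle\nu,\nu\rangle}\prod_k\prod_{l=1}^{m_k}\frac{(1+t^{2l-1})^g}{1-t^{2l}} .
\]

\begin{corollary}
With $D_n=(2g-2)n^2+2n=\dim\X_n$, we have
\[
\sum_{n\geq0}t^{-D_n}P_t(\X_n)\,z^n=\frac{\sum_\nu t^{-2\ell(\nu)}h_\nu\, z^{|\nu|}}{\sum_\nu h_\nu\, z^{|\nu|}} .
\]
\end{corollary}
\begin{proof}
For $\phi$ of type $\nu$ we have $G_\phi=\prod GL_{m_k}$, and the fixed locus retracts onto $G_\phi^g$. Its equivariant cohomology is $H^*(BG_\phi)\otimes H^*(G_\phi)^{\otimes g}$. Since $\dim G_e=\langle\nu,\nu\rangle$, we get $d_e=D_n+(2-2g)\langle\nu,\nu\rangle-2\ell(\nu)$. So $E_\phi$ has Poincar\'e series $t^{D_n-2\ell(\nu)}h_\nu$. For $T^*(GL_n^g)$ the corresponding series is $t^{(2g-2)n^2}h_\nu$.

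The flats are defined by equations $x_k=x_l$ and $x_k=0$. Thus $\det$ is regular by Remark \ref{rem:regular}, and $\cB$ consists of the vectors $\beta=(1^a,0^{n-a})$. For such a $\beta$,
\[
\M^\beta=T^*(GL_a^g)\times T^*(GL_{n-a}^g\times\C^{n-a}),\qquad d_\beta=D_n-(2g-2)a^2-D_{n-a},
\]
and $\chi-\beta$ is the determinant of $GL_{n-a}$. The recursion for this product involves only the second factor, so its series $Q$ is the product of the series of the two factors. After division by $t^{D_n}$, equation \eqref{eq:recursion} becomes
\[
\sum_{|\nu|=n}t^{-2\ell(\nu)}h_\nu=\sum_{a=0}^n\Big(\sum_{|\nu|=a}h_\nu\Big)\,t^{-D_{n-a}}P_t(\X_{n-a}). \qedhere
\]
\end{proof}

\subsection{Cohomology Not Seen by Tori}\label{sec:curve}
Let $h$ be a polynomial of degree $2g+1$ with distinct roots, and let $\Sigma$ be the affine curve $z^2=h(y)$. The group $SL_2$ acts by conjugation on the smooth fourfold
\[
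Y=\big\{(x,y,z)\in\mathfrak{sl}_2\times\C^2:\ \det x=z^2-h(y)\big\}.
\]
The varieties $Y$ and $Y^T$ are the smoothings of $A_{2g}$ singularities in dimensions $4$ and $2$. They are homotopy equivalent to wedges of $2g$ spheres of those dimensions. Hence $\M=T^*(Y\times\C^2)$, and the fixed locus in $\M$ of every torus in $SL_2\times\Gm$, have only even cohomology. However, $Y^{SL_2}=\Sigma$.

Apply Proposition \ref{prop:rankone} to $\sR=T^*Y$, where $r=c=4$. We obtain
\[
P_t(\X)=\frac{1+2gt^4}{1-t^2}+t^2(1+2gt)-\frac{t^2(1+2gt^2)}{1-t^2}=1+t^2+2gt^3 .
\]
Theorem \ref{thm:main}(2) gives a surjection $H^1(\Sigma)(-1)\rightarrow H^3(\X)$. By the count of dimensions, it is an isomorphism.

\section{Appendix: A Kempf--Ness Theorem}
Here we compare $\X$ with the hyperk\"ahler quotient. Mayrand \cite{Mayrand} proved such a comparison under a growth condition expressed through a K\"ahler potential. He also showed that it can fail for a potential that is merely proper and bounded below. The criterion below is expressed through the distance function.

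Let the Hamiltonian $G$-variety $\M$ be connected, with a $K$-invariant K\"ahler metric and a real moment map $\mu_{\R}$. Our sign convention is that $\exp(ita)$ is the gradient flow of $\langle\mu_{\R},a\rangle$ for $a\in\fk$. Assume that $\langle\mu_{\R},a\rangle$ vanishes on $\M^a$ for each $a\in\fk$; this holds for the moment map defined by an invariant potential. Define $\xi\in\fk^*$ by $\chi(\exp ia)=e^{\xi(a)}$, and let $\delta$ be the distance to a base point.

\begin{prop}\label{prop:KN}
Suppose that each regular function on $\M$ is $O(\exp(c\,\delta^2))$ for some $c$. If $\chi$ is regular, then the map $G\times_K\big(\N\cap\mu_{\R}^{-1}(\xi)\big)\rightarrow\N^{\sst}$ is a diffeomorphism. In particular, $\big(\N\cap\mu_{\R}^{-1}(\xi)\big)/K\cong\X$.
\end{prop}
\begin{proof}
Put $m_t=\exp(ita)m$ and $w(t)=\langle\mu_{\R}(m_t),a\rangle$, so that $w'(t)=|\dot m_t|^2$. If $w(\infty)$ is finite, the Cauchy--Schwarz inequality gives
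\[
\on{dist}(m_s,m_t)^2\leq(t-s)\big(w(\infty)-w(s)\big)\qquad\text{for } t\geq s.
\]
Thus $\delta(m_t)^2=o(t)$, and every regular function is bounded by $e^{o(t)}$ along the path. A weight vector $\psi\in\C[\M]$ satisfies $\psi(m_t)=e^{kt}\psi(m)$ for some real $k$, so $\psi(m)=0$ if $k>0$. It follows that $m_t$ converges to a point of $\M^a$. We conclude that $w(\infty)=0$ if $m_t$ converges, and that $w(\infty)=+\infty$ otherwise.

If $\mu_{\R}(m)=\xi$, then $\xi(a)=w(0)\leq0$ whenever $m_t$ converges. This is the Hilbert--Mumford criterion for the semistability of $m$.

Conversely, let $m\in\N^{\sst}$, and suppose that $m_t$ converges for some $a\neq0$. If $a$ is rational, then $\xi(a)<0$, since equality would give a semistable limit with infinite stabilizer. The same inequality holds for all such $a$, because within a maximal torus they form, together with $0$, a rational polyhedral cone. Hence $w(\infty)>\xi(a)$ for every $a\neq0$.

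The Kempf--Ness function of $m$ on $G/K$ has derivative $w(t)-\xi(a)$ along the geodesic rays from the base point. It is strictly convex, since $G_m$ is finite. Its slope is eventually positive on each ray, so it is proper and has exactly one critical point. The map in the statement is therefore bijective. It is also a local diffeomorphism, because the directions $i\fk\cdot m$ span the normal space to the level set in $\N^{\sst}$.
\end{proof}

\end{document}
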